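\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{rema}[prop]{Remark}

\def\bA{{\mathbb A}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\bF{{\mathbb F}}
\def\Gm{{\mathbb G}_m}
\def\cO{{\mathcal O}}
\def\cE{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\Sym{\mathrm{Sym}}
\def\Br{\mathrm{Br}}
\def\Pic{\mathrm{Pic}}
\def\PGL{\mathrm{PGL}}

\title[Accumulating covers of Fano manifolds]{On accumulating covers of Fano manifolds in Manin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lehmann and Tanimoto conjectured that the adjoint rigid covers occurring in Manin's Conjecture are birational to covers of $\bQ$-Fano varieties which are \'etale in codimension one. We disprove this in every dimension at least three. We show that on a smooth Fano variety the Galois closure of such a cover can even be of general type. We also show that the twists of a Galois cover can invalidate the predicted leading constant for an ample height on a smooth Fano variety, in a case where there is no Brauer group to correct it.
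\end{abstract}

\maketitle

\section{Introduction}

Suppose that $X$ is a smooth projective variety over a number field $F$, and that $\cL=(L,\|\cdot\|)$ is a big and nef line bundle with an adelic metric. For $Q\subset X(F)$ we write $N(Q,\cL,B)$ for the number of points of $Q$ of height at most $B$. The Fujita invariant $a(X,L)$ is the least real number $t$ for which $K_X+tL$ is pseudo-effective. The invariant $b(F,X,L)$ is the codimension of the smallest supported face of the pseudo-effective cone containing $K_X+a(X,L)L$. When $X$ is Fano, Manin's Conjecture (\cite{BM90}, \cite{Pey95}, \cite{BT98}, \cite{Pey03}) asks for a thin set $\Theta\subset X(F)$ such that
\begin{equation}\label{eq:manin}
N(X(F)\smallsetminus \Theta,\cL,B)\sim c(\cL)\,B^{a(X,L)}(\log B)^{b(F,X,L)-1},
\end{equation}
with an explicit constant $c(\cL)$.

Lehmann and Tanimoto \cite{LT17} studied the geometry behind the set $\Theta$. Its contributions come from families of subvarieties and from covers. We call a dominant generically finite morphism $f:Y\to X$ of smooth projective varieties, of degree at least $2$, an \emph{adjoint rigid $a$-cover} if
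\[
a(Y,f^*L)=a(X,L)\qquad\text{and}\qquad \kappa(K_Y+a(X,L)f^*L)=0.
\]
These covers are the subject of this paper. We consider first their geometry and then their effect on the constant $c(\cL)$.

\subsection{The structure of covers}
Over an algebraically closed field of characteristic $0$, a uniruled variety with a big and nef divisor has only finitely many adjoint rigid $a$-covers up to birational equivalence. This was conjectured in \cite{LT17} and proved by Sengupta \cite{Sen21}. It is an ingredient in the theorem of \cite{LST22} that the geometric exceptional set is thin. These results do not describe the covers. The description proposed in \cite[Section 1.2]{LT17} is that they all come from fundamental groups of smooth loci of $\bQ$-Fano varieties.

\begin{conj}[Lehmann--Tanimoto]\label{conj:LT}
Let $L$ be a big and nef $\bQ$-divisor on a smooth projective uniruled variety $X$ over an algebraically closed field of characteristic $0$. Then each adjoint rigid $a$-cover of $(X,L)$ has a birational model $Y'\to X'$ which is \'etale in codimension $1$, with $X'$ and $Y'$ both $\bQ$-Fano.
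\end{conj}

The conjecture holds for surfaces by \cite[Theorem 1.8]{LT17}, and the $a$-covers of smooth Fano threefolds are classified in \cite{BLRT22}. Models of this kind for Fano manifolds of any dimension are studied in \cite[Theorem 6.15]{JLR26}. The conjecture also holds for Galois covers (Proposition \ref{prop:galois}).

If a cover satisfies Conjecture \ref{conj:LT}, then its Galois closure is rationally connected. Our main theorem shows that the opposite extreme occurs, even for the anticanonical polarization of a Fano manifold.

\begin{theo}\label{theo:main}
For every integer $k\geq 4$ there are a smooth Fano variety $X$ and a generically finite morphism $f:Y\to X$ of degree $k$ from a smooth projective variety, all defined over $\bQ$, with the following properties over $\overline{\bQ}$.
\begin{enumerate}
\item The map $f$ is an adjoint rigid $a$-cover of $(X,-K_X)$.
\item We have $b(Y,-f^*K_X)\geq b(X,-K_X)$.
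\item The Galois closure of $f$ has group $S_k$ and is of general type.
\end{enumerate}
In particular Conjecture \ref{conj:LT} is false. Moreover, $f$ is not birational to a cover \'etale in codimension $1$ of any normal projective variety carrying an effective pluri-anticanonical divisor.
\end{theo}

\begin{rema}
By (1) and (2), the growth rate predicted for $Y$ is at least the one predicted for $X$. Thin sets are negligible among equidistributed points \cite{BL19}. So if $Y$ has its predicted number of points, this cover has to enter the exceptional set for equidistribution on $X$. We do not prove this lower bound for $Y$.
\end{rema}

The varieties in Theorem \ref{theo:main} have large dimension. A second construction shows that the theorem of \cite{LT17} for surfaces cannot be extended to any higher dimension.

\begin{theo}\label{theo:threefold}
For every $r\geq3$ there are a smooth projective uniruled variety $X$ of dimension $r$ over $\overline{\bQ}$, a big and nef divisor $L$, and an adjoint rigid $a$-cover of degree $3$ whose Galois closure is birational to $C\times\bP^{r-1}$, where $C$ is an elliptic curve. Thus Conjecture \ref{conj:LT} holds in dimension $r$ if and only if $r\leq 2$.
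\end{theo}

\subsection{The leading constant}
Suppose now that the adjoint divisor of $(X,L)$ is rigid, and let $U\subset X$ be the complement of its support. When $U$ has a Galois \'etale cover, each twist of the cover may carry a positive proportion of the rational points. This was observed in \cite[Example 8.7]{LT17}, and \cite[Question 8.5]{LT17} asks whether the constants of the twists add up to that of $X$. Loughran and Santens have since modified $c(\cL)$ using the full Brauer group of $U$; see \cite[Section 2]{LS26}. We show that this does not repair the conjecture.

\begin{theo}\label{theo:constant}
There are a smooth rational Fano variety $X$ over $\bQ$ and an ample adelically metrized line bundle $\cL$ with rigid adjoint divisor such that $a(X,L)=b(\bQ,X,L)=1$, $\Br(U)=\Br(\bQ)$, and
\[
\liminf_{B\to\infty}\frac{N(X(\bQ),\cL,B)}{B}<c(\cL).
\]
Here $c(\cL)$ is the constant of \cite{BT98} or that of \cite{LS26}. In particular \eqref{eq:manin} fails for every subset $\Theta\subset X(\bQ)$.
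\end{theo}

\begin{rema}
The counterexample to \eqref{eq:manin} in \cite{LT26} is a threefold whose anticanonical divisor is big but not nef. The equidistribution principle recalled in that paper assumes that $\overline U$ is simply connected. In Theorem \ref{theo:constant} the fundamental group of $\overline U$ is $A_5$, and the proof shows that the assumption is needed even when the Brauer group is trivial. Our line bundle $L$ is not proportional to $-K_X$. We do not decide Manin's Conjecture for anticanonical heights on smooth Fano varieties.
\end{rema}

Section \ref{sec:prelim} relates Conjecture \ref{conj:LT} to Galois closures. Theorem \ref{theo:main} is proved in Section \ref{sec:fano} and Theorem \ref{theo:threefold} in Section \ref{sec:threefold}. Section \ref{sec:twists} treats twists and proves Theorem \ref{theo:constant}.

\section{Preliminaries}\label{sec:prelim}

Until Section \ref{sec:twists} the ground field $F$ is algebraically closed of characteristic $0$. A normal projective variety $V$ has \emph{Fano type} if there is a klt pair $(V,\Delta)$ with $-(K_V+\Delta)$ ample. The \emph{Galois closure} of a cover $Y\to X$ means a smooth projective model of the Galois closure of $F(Y)/F(X)$.

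\subsection{Rigid adjoint divisors}

\begin{lemm}\label{lemm:rigid}
Let $L$ be a big and nef divisor on a smooth projective variety $Y$ of positive dimension. Suppose that $K_Y+L\sim D\geq0$ and that every regular function on $Y\smallsetminus \mathrm{Supp}(D)$ is constant. Then $\kappa(D)=0$ and $a(Y,L)=1$.
\end{lemm}

\begin{proof}
Sections of $jD$ are regular functions on $Y\smallsetminus\mathrm{Supp}(D)$, so $\kappa(D)=0$. If $K_Y+tL$ were pseudo-effective for some $t<1$, then $D$ would be big.
\end{proof}

In this situation $b(Y,L)$ is the codimension in $N^1(Y)$ of the span of the components of $D$. See \cite[Section 3]{LTT18} and the proof of \cite[Proposition 5.1]{LT17}.

\subsection{Galois closures}

\begin{lemm}\label{lemm:closure}
Let $g:Y'\to X'$ be a surjective generically finite morphism of normal projective varieties which is \'etale over every codimension $1$ point of $X'$. Let $Z$ be its Galois closure.
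\begin{enumerate}
\item If $X'$ has Fano type, then $Z$ is rationally connected.
\item If $|-jK_{X'}|\neq\emptyset$ for some $j>0$, then $\kappa(Z)\leq0$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $h:Z'\to X'$ be the normalization of $X'$ in $F(Z)$. A compositum of extensions unramified over a discrete valuation is again unramified. Hence $h$ is \'etale in codimension $1$ and $K_{Z'}=h^*K_{X'}$.

In case (1) the pair $(Z',h^*\Delta)$ is klt by \cite[Proposition 5.20]{KM98}, so $Z'$ has Fano type. Such a variety is rationally connected by \cite{Zha06}. In case (2) we have $|-jK_{Z'}|\neq\emptyset$, so $h^0(Z',ijK_{Z'})\leq1$ for all $i>0$. Pluricanonical forms on $Z$ inject into those on $Z'$.
\end{proof}

The next statement is a routine use of the minimal model program. We include it to show that counterexamples cannot be Galois.

\begin{prop}\label{prop:galois}
Conjecture \ref{conj:LT} holds when $F(Y)/F(X)$ is Galois.
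\end{prop}

\begin{proof}
We may assume that the Galois group $\Gamma$ acts regularly on $Y$. Put $a=a(X,L)$. By \cite{BCHM10} we can write $K_X+aL\sim_{\bQ}E\geq0$. Then $K_Y+af^*L\sim_\bQ f^*E+R$, where $R$ is the ramification divisor.

Run the $\Gamma$-equivariant $(K_Y+af^*L)$-MMP (\cite{BCHM10}, \cite{Pro21}). Since the Iitaka dimension is $0$, it contracts all of $f^*E+R$ and ends with a variety of Fano type. Let $Y'$ be the anticanonical model of this variety. It is a klt Fano variety with a $\Gamma$-action, and $Y\dashrightarrow Y'$ extracts no divisor. A prime divisor of $Y$ with nontrivial inertia group lies in $R$, so it is contracted. Hence $Y'\to Y'/\Gamma$ is \'etale in codimension $1$, and $Y'/\Gamma$ is also a klt Fano variety.
\end{proof}

\section{Covers of Fano manifolds}\label{sec:fano}

We construct a Fano manifold carrying a rank two bundle and a twisted binary form on it. The cover chooses a linear factor of the form. Forms with a chosen simple factor can be put in a normal form, as is done for reducible binary quartics in \cite{BS15}. Here the normal form will show that the ramification divisor is rigid.

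\subsection{The construction}
Fix $k\geq4$ and set
\begin{gather*}
u=9,\qquad w=7k-6,\qquad d=uw,\qquad m=\tfrac{k(k+1)}2+2,\\
N=2m+k-2,\qquad n=Nd+1-(k+1)w-u .
\end{gather*}
Note that $n\geq N+2$. Let $W$ be a vector space of dimension $m$. Let $G=\mathrm{Gr}(2,W)$, with tautological subbundle $S$ and Pl\"ucker class $\sigma=c_1(S^\vee)$. Let $P=\bP^{n-1}$, with coordinates $x$ and hyperplane class $H$. We suppress pullbacks of divisor classes from the notation.

Let $A$ be the total space of the bundle
\[
\cE=(\Sym^kS)(wH)\oplus(\textstyle\bigwedge^2S)(uH)
\]
on $G\times P$, and let $(\Phi,q)$ be the tautological section of $\cE$ on $A$. We regard $\Phi$ as a binary form, whose linear factors are lines in $S$.

There is a second description of $A$. Let $T$ be the total space of $\Sym^kS\oplus\bigwedge^2S$ on $G$, so that $\dim T=N$. The natural map
\[
T\longrightarrow V:=\Sym^kW\oplus\textstyle\bigwedge^2W
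\]
is proper, and it is injective where $q\neq0$. Let $\Gamma\subset V$ be its image. Let $\Gm$ act with weight $1$ on $\bA^n$ and with weights $w$ and $u$ on the two summands of $V$ and of $T$. Then
\[
A=\big((\bA^n\smallsetminus0)\times T\big)/\Gm .
\]

The polynomials of weighted degree $d$ on $\bA^n\times V$ include a power of each coordinate. So they define a finite morphism from the weighted projective space $\bP(\bA^n\times V)$. They also give a base point free subsystem of $|dH|$ on $A$, whose associated morphism is generically finite. Choose $N$ general such polynomials $g_1,\dots,g_N$ and put
\[
X=\{g_1=\dots=g_N=0\}\subset A .
\]
We will impose only finitely many dense open conditions on the $g_i$, so they may be taken with coefficients in $\bQ$.

We need three more vector bundles. Let $\bP(S)\to G$ parametrize lines $\ell\subset S$, and put $\lambda=c_1(\ell^\vee)$. On the $k$-fold fiber product $\bP(S)^k_G$ we write $\ell_i$ and $\lambda_i$ for the corresponding objects.
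\begin{itemize}
\item $A_Y$ is the total space of $(\ell\cdot\Sym^{k-1}S)(wH)\oplus(\bigwedge^2S)(uH)$ on $\bP(S)\times P$.
\item $A_R\subset A_Y$ is the subbundle on which $\Phi$ is divisible by $\ell^2$.
\item $A_Z$ is the total space of $(\ell_1\otimes\dots\otimes\ell_k)(wH)\oplus(\bigwedge^2S)(uH)$ on $\bP(S)^k_G\times P$.
\end{itemize}
Each of these maps properly to $A$, and is generically finite onto its image. Let $Y$, $R$ and $Z$ be the preimages of $X$ in $A_Y$, $A_R$ and $A_Z$. Let $f:Y\to X$ be the projection.

Thus $X,Y,R,Z$ are preimages of a general linear space of codimension $N$ under morphisms from smooth irreducible varieties. The images of these morphisms have dimension at least $N+n-2>N$. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou83}, all four are smooth and irreducible, and
\[
\dim X=\dim Y=\dim Z=n-1,\qquad \dim R=n-2 .
\]
We may also assume that at a general point of $X$ we have $q\neq0$ and $\Phi$ has $k$ distinct linear factors.

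\begin{lemm}\label{lemm:fano}
The variety $X$ is projective and finite over $G\times P$. The divisor $H$ is big and nef on $X$, and $-K_X=\sigma+H$. In particular $X$ is Fano.
\end{lemm}

\begin{proof}
The variety $(\Gamma\smallsetminus0)/\Gm$ has dimension $N-1$. So the $g_i$ have no common zero on $\{0\}\times(\Gamma\smallsetminus0)$. Their zero locus $\widehat X\subset\bA^n\times\Gamma$ therefore meets $\{x=0\}$ only at the origin. By the graded Nakayama lemma, $\widehat X$ is finite over $\bA^n$.

The map $X\to(\widehat X\smallsetminus0)/\Gm$ is proper, and injective where $q\neq0$. Hence $X\to P$ is proper and generically finite, so $H$ is big and nef. The morphism $X\to G\times P$ is proper and affine, hence finite.

Finally, $c_1(\cE)=((k+1)w+u)H-\big(\frac{k(k+1)}2+1\big)\sigma$. Adjunction gives
\[
K_X=-m\sigma-nH-c_1(\cE)+NdH=-\sigma-H .\qedhere
\]
\end{proof}

\subsection{The ramification divisor}

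\begin{lemm}\label{lemm:ram}
We have $K_Y-f^*K_X\sim R$.
\end{lemm}

\begin{proof}
The relative canonical class of $\bP(S)\to G$ is $\sigma-2\lambda$, and $c_1(S/\ell)=\lambda-\sigma$. In $\bP(S)\times_GX$ the variety $Y$ is the zero locus of the image of $\Phi$ in $(S/\ell)^{\otimes k}(wH)$. Therefore
\[
K_Y-f^*K_X=\sigma-2\lambda+k(\lambda-\sigma)+wH=wH+(k-2)\lambda-(k-1)\sigma .
\]
In $Y$ the divisor $R$ is the zero locus of the image of $\Phi$ in $\ell\otimes(S/\ell)^{\otimes(k-1)}(wH)$. This line bundle has the same class.
\end{proof}

\begin{prop}\label{prop:rigid}
Every regular function on $Y\smallsetminus R$ is constant.
\end{prop}

\begin{proof}
Let $\bP'$ be the weighted projective space with the following coordinates and weights, where $1\leq j\leq k-1$:
\[
\begin{array}{c|ccccc}
\text{coordinate}&x\in\bA^n&e\in W&e'\in W&c_j\in\bA^1&p\in\bA^1\\ \hline
\text{weight}&1&1&7&6j&1
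\end{array}
\]
The expressions
\begin{equation}\label{eq:normalform}
\Phi=e\cdot\big(e'^{\,k-1}+c_1e'^{\,k-2}e+\dots+c_{k-1}e^{k-1}\big),\qquad q=p\;e\wedge e'
\end{equation}
are homogeneous of weights $7k-6=w$ and $9=u$. Let $\Omega\subset\bP'$ be the open set where $x\neq0$ and $e\wedge e'\neq0$. Together with $\ell=\langle e\rangle$ and $S=\langle e,e'\rangle$, the formulas \eqref{eq:normalform} define a morphism
\[
\psi:\Omega\longrightarrow A_Y\smallsetminus A_R .
\]
This morphism is surjective. Indeed, if $\Phi=e\cdot\Phi'$ and $e$ does not divide $\Phi'$, then we can choose $e'\in S$ with $\Phi'\equiv e'^{\,k-1}$ modulo $e$.

Substituting \eqref{eq:normalform} into the $g_i$ gives $N$ homogeneous polynomials on $\bP'$. Their zero locus in $\Omega$ is $\psi^{-1}(Y\smallsetminus R)$. Choose an irreducible component of this locus which dominates $Y$, and let $Y'$ be its closure in $\bP'$. Then $\dim Y'\geq\dim\bP'-N$.

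We claim that $Y'\smallsetminus\Omega$ has codimension at least $2$ in $Y'$. The locus $\{x=0\}$ has codimension $n\geq N+2$ in $\bP'$. The locus $\{x\neq0,\ e\wedge e'=0\}$ has codimension $m-1\geq2$ in $\bP'$. Our linear system has no base point on it, since it contains the $x_i^d$. So the general polynomials $g_i$ cut it in a subset of codimension at least $N+m-1$ in $\bP'$. This proves the claim.

A regular function on $Y\smallsetminus R$ pulls back to a regular function on $Y'\cap\Omega$. By the claim it extends to the normalization of the projective variety $Y'$, so it is constant.
\end{proof}

\subsection{The Galois closure}

\begin{prop}\label{prop:gentype}
The variety $Z$ is the Galois closure of $f$, with group $S_k$, and it is of general type.
\end{prop}

\begin{proof}
Over the open set where $\Phi$ has $k$ distinct linear factors, $Z\to X$ is the $S_k$-torsor of orderings of the factors, and $Y$ is its quotient by $S_{k-1}$. Since $Z$ is irreducible, the first assertion follows.

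The canonical class of $\bP(S)^k_G\times P$ is $(k-m)\sigma-2\sum\lambda_i-nH$. The bundle defining $A_Z$ has first Chern class $(w+u)H-\sum\lambda_i-\sigma$. Put $\gamma=\binom k2+1$. By adjunction,
\[
K_Z=(k+1-m)\sigma-\sum\lambda_i+(Nd-n-w-u)H=(kw-1)H-\sum\lambda_i-\gamma\sigma .
\]
On $Z$, both $\Phi$ and $q$ are nonzero sections of line bundles. Their divisors are
\[
D_1\sim wH-\sum\lambda_i\qquad\text{and}\qquad D_2\sim uH-\sigma .
\]
Thus $K_Z\sim D_1+\gamma D_2+\delta H$, where
\[
\delta=(k-1)w-1-\gamma u=\frac{5k^2-17k-8}{2}.
\]
This is positive for $k\geq4$. Since $H$ is big, so is $K_Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Lemma \ref{lemm:fano}, $X$ is a smooth Fano variety, so $a(X,-K_X)=1$ and $b(X,-K_X)=\rho(X)$. Statement (1) follows from Lemma \ref{lemm:ram}, Proposition \ref{prop:rigid} and Lemma \ref{lemm:rigid}.

Since $R$ is irreducible, $b(Y,-f^*K_X)=\rho(Y)-1$. The $N$ forms $g_i(x,0,0)$ have a common zero in $P$ because $N\leq n-1$. So $X$ has a point where $\Phi=0$, and the fiber of $f$ over it is $\bP^1$. An ample class on $Y$ is therefore not pulled back from $X$. Hence $\rho(Y)\geq\rho(X)+1$, which is (2).

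Statement (3) is Proposition \ref{prop:gentype}. The remaining assertions follow from Lemma \ref{lemm:closure}.
\end{proof}

\section{Threefolds}\label{sec:threefold}

The cubic surface $U_+U_-z=y^3$ is a quotient of $\bP^2$ by $\mu_3$. We twist this quotient map over $\bP^1$, with a monodromy that exchanges $U_+$ and $U_-$.

Let $\pi:C\to\bP^1$ be a double cover by an elliptic curve, and let $s=(s_0:s_1)$ be the coordinate on $\bP^1$. Choose a line bundle $\cN$ of degree $2$ on $C$ such that $\cN\otimes\pi^*\cO(-1)$ is not $3$-torsion. Put $\cM=\cN^{\otimes3}\otimes\pi^*\cO(-2)$. Both $\cN$ and $\cM$ have degree $2$ and differ from $\pi^*\cO(1)$, so
\[
\pi_*\cN\cong\pi_*\cM\cong\cO^{\oplus2}.
\]
Let $v=(v_0,v_1)$ and $U=(U_0,U_1)$ be fiber coordinates on these two bundles. The norm maps are forms $Q'(s;v)$ and $Q(s;U)$ of bidegree $(2,2)$. In a local parameter $t$ on $\bP^1$ and an \'etale local frame, $Q$ is a unit times $U_0^2-t^\epsilon U_1^2$. Here $\epsilon=1$ at the four branch points and $\epsilon=0$ elsewhere.

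The cubing map $\pi_*\cN\to\pi_*\cM\otimes\cO(2)$ is given by a pair $\Psi(s;v)$ of forms of bidegree $(2,3)$. After scaling we have
\begin{equation}\label{eq:norm}
Q(s;\Psi(s;v))=Q'(s;v)^3 .
\end{equation}
In $\bP^1\times\bP^1$ the pair $\Psi$ vanishes at exactly four points, the nilpotent directions over the branch points.

Consider the $\bP^3$-bundle over $\bP^1$ with Cox coordinates $s_0,s_1$ of class $h$, coordinates $U_0,U_1,y$ of class $\xi$, and $z$ of class $\xi-2h$. Let $X_0$ be the irreducible hypersurface
\[
Q(s;U)\,z=y^3 .
\]

\begin{lemm}\label{lemm:canonical}
The threefold $X_0$ has Gorenstein canonical singularities, and $-K_{X_0}=\xi$ is big and nef.
\end{lemm}

\begin{proof}
The ambient space has anticanonical class $4\xi$, and $X_0\sim3\xi$. So $-K_{X_0}=\xi$. This class is generated by the sections $U_i$, $y$ and $zs_is_j$. It is big on $X_0$, because $\xi+h$ is ample, $3\xi=2(\xi+h)+(\xi-2h)$, and $z$ does not vanish identically on $X_0$.

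Where $U\neq0$, the divisors $Q=0$ and $z=0$ are smooth and transversal. So there $X_0$ is smooth or locally a product of an $A_2$ singularity with a line. Where $U=0$ we have $y=0$ and $z\neq0$, and the local equation is $U_0^2-t^\epsilon U_1^2=y^3$. For $\epsilon=0$ this is again such a product. For $\epsilon=1$ the section $t=y$ is a $D_4$ singularity. Thus $X_0$ has compound Du Val singularities, and these are canonical \cite[Section 5.3]{KM98}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:threefold}]
Let $\beta:X\to X_0$ be a resolution and put $L=\beta^*\xi$. By Lemma \ref{lemm:canonical}, $K_X+L$ is linearly equivalent to an effective $\beta$-exceptional divisor. Hence $a(X,L)=1$ by Lemma \ref{lemm:rigid}.

By \eqref{eq:norm}, the formulas
\[
U=\Psi(s;v),\qquad y=x\,Q'(s;v),\qquad z=x^3
\]
define a rational map $g:\bP^1\times\bP^2\dashrightarrow X_0$ over $\bP^1$, where $(v_0:v_1:x)$ are the coordinates on $\bP^2$. It is defined away from four points, and
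\[
g^*\xi=\cO(2,3)=-K_{\bP^1\times\bP^2}.
\]

We compute the extension of function fields. Over $F(C)$ we may choose affine coordinates $v_+,v_-$ on the generic fiber $\bP^2$ which are exchanged by the involution $\iota$ of $F(C)/F(\bP^1)$. In these coordinates $g$ is
\[
(v_+,v_-)\longmapsto(v_+^3,\ v_-^3,\ v_+v_-).
\]
This is the quotient by $\tau(v_+,v_-)=(\zeta v_+,\zeta^{-1}v_-)$, where $\zeta$ is a primitive cube root of unity. Since $\iota\tau\iota=\tau^{-1}$, the group $\langle\tau,\iota\rangle\cong S_3$ acts on $F(C)(v_+,v_-)$. Its fixed field is $F(X)$, and the fixed field of $\iota$ is $F(\bP^1\times\bP^2)$. So $g$ is dominant of degree $3$, and its Galois closure is birational to $C\times\bP^2$.

Let $\mu:Y\to\bP^1\times\bP^2$ be a smooth model on which $g$ induces a morphism $f:Y\to X$. By the ramification formula, $K_Y+f^*L\sim D\geq0$. Now $\mu_*D\sim K_{\bP^1\times\bP^2}+g^*\xi\sim0$, so $D$ is $\mu$-exceptional. By Lemma \ref{lemm:rigid}, $f$ is an adjoint rigid $a$-cover.

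This proves the case $r=3$. For larger $r$, take the product with $\bP^{r-3}$, polarized anticanonically. Since $C\times\bP^{r-1}$ is not rationally connected, Conjecture \ref{conj:LT} fails by Lemma \ref{lemm:closure}. It holds for surfaces by \cite[Theorem 1.8]{LT17}, and it is vacuous for curves.
\end{proof}

\section{Twists and the leading constant}\label{sec:twists}

We now work over $\bQ$. We construct a Fano variety on which almost all points of bounded height come from finitely many twists of an $A_5$-cover.

\subsection{The predicted constant}
Suppose that $a(X,L)=1$, that $K_X+L$ has a section $\omega$ with rigid divisor, and that the complement $U$ of this divisor satisfies $\Br(U)=\Br(\bQ)$. Suppose also that $X$ is rational, so that it satisfies weak approximation.

Regard $\omega$ as a top form with values in $L$. The metric turns it into a measure $\tau_v=\|\omega\|_v$ on each $X(\bQ_v)$. With the usual convergence factors these measures define the Tamagawa measure $\tau_\cL$ on $U(\bA_\bQ)$. Under our assumptions the constants of \cite{BT98} and \cite[Section 2]{LS26} have the form
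\begin{equation}\label{eq:constant}
c(\cL)=c_0\cdot\tau_\cL(U(\bA_\bQ)),
\end{equation}
where $c_0>0$ does not depend on the metric and the volume is finite and positive. We need no further information about $c(\cL)$.

\subsection{A bundle of Mukai--Umemura threefolds}
Let $D$ be the Hamilton quaternion algebra over $\bQ$, and let $\mathbf G=\mathrm{GL}_1(D)$, a form of $\mathrm{GL}_2$. It acts through $\mathrm{SO}_3$ on the space $V$ of harmonic sextics in three variables. Over $\overline\bQ$ this is the representation $\Sym^{12}\otimes\det^{-6}$.

Klein's icosahedral form is defined over $\bQ$ in $V$. To see this, put $\nu=x+iy$ and let $\zeta$ be a primitive fifth root of unity. The sum of the sixth powers of the linear forms dual to the six vertex axes of an icosahedron is
\[
z^6+5^{-3}\sum_{j=0}^4(z+\zeta^{-j}\nu+\zeta^j\bar\nu)^6 .
\]
It has rational coefficients. Its harmonic part $\phi$ is nonzero, because the term $z(\nu^5+\bar\nu^5)$ occurs. So $\phi$ spans the line of $A_5$-invariants in $V$.

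Let $M\subset\bP(V\oplus\bQ)=\bP^{13}$ be the closure of the orbit of $(\phi:1)$, and let $t$ be the last coordinate. By \cite{MU83}, $M$ is a smooth Fano threefold of Picard rank $1$ with $-K_M=\cO(1)$. The open orbit is $\{t\neq0\}$, and it is a form of $\PGL_2/A_5$.

Let $\mathrm{St}\subset D^{46}$ be the open subvariety which over $\overline\bQ$ consists of the $92\times2$ matrices of rank $2$. Then $\mathrm{St}/\mathbf G$ is a form of $\mathrm{Gr}(2,92)$. Put
\[
X=(\mathrm{St}\times M)/\mathbf G .
\]
This is a smooth projective variety of dimension $183$. Let $\sigma$ be the Pl\"ucker class and let $\eta$ be the class induced by $\cO_M(1)$. Both are defined over $\bQ$. Set
\[
L=15\eta+92\sigma,\qquad U=\{t\neq0\}\subset X .
\]

\begin{lemm}\label{lemm:MU}
The variety $X$ is rational and Fano, and $L$ is ample. The adjoint divisor is rigid with support $X\smallsetminus U$. We have $a(X,L)=b(\bQ,X,L)=1$ and $\Br(U)=\Br(\bQ)$.
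\end{lemm}

\begin{proof}
The variety $X$ contains $D^{45}\times M$ as an open subset. A prime Fano threefold of degree $22$ with a rational point is rational \cite[Theorem 1.1]{KP23}. So $X$ is rational.

Over $\overline\bQ$, the line bundle $\cO(-\eta-6\sigma)$ is a subbundle of $\Sym^{12}S\oplus(\det S)^{\otimes6}$, and hence of a trivial bundle. So $\eta+6\sigma$ is nef and relatively ample. It follows that $i\eta+j\sigma$ is ample whenever $j>6i>0$. As $\PGL_2$ has no characters, the relative anticanonical class is $\eta$. Thus $-K_X=\eta+92\sigma$ and $L$ are ample, and $K_X+L=14\eta$ has the section $\omega=t^{14}$.

Let $\widetilde U\subset\bP^{183}$ be the projectivization of $\overline{\mathrm{St}}$. Its complement has codimension $91$, and $\overline U$ is its quotient by a free action of $A_5$. So regular functions on $U$ are constant, and Lemma \ref{lemm:rigid} gives rigidity and $a=1$. Since $\rho(X)=2$ and $\eta\neq0$, we get $b=1$.

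By purity, $\Pic(\widetilde U)=\bZ$ and $\Br(\widetilde U)=0$. As $A_5$ is perfect, the Hochschild--Serre spectral sequence gives an exact sequence
\[
0\to\Pic(\overline U)\to\bZ\to H^2(A_5,\overline\bQ^\times)\to\Br(\overline U)\to H^1(A_5,\bZ)=0 .
\]
The group $H^2(A_5,\overline\bQ^\times)$ has order $2$. The image of $\cO(1)$ in it is nonzero, because $A_5\subset\PGL_2$ does not lift to $\mathrm{GL}_2$. So $\Br(\overline U)=0$. Also $\Pic(\overline U)\cong\bZ$ with trivial Galois action, so $H^1(\bQ,\Pic(\overline U))=0$. Hence $\Br(U)=\Br(\bQ)$.
\end{proof}

\subsection{Accumulation on twists}

\begin{prop}\label{prop:tail}
For any adelic metric $\cL$ on $L$ we have $N(X(\bQ),\cL,B)=O(B)$. For every $\varepsilon>0$ there is a thin set $\Theta_\varepsilon$ such that
\[
N(X(\bQ)\smallsetminus\Theta_\varepsilon,\cL,B)\leq\varepsilon B\qquad\text{for all }B>0 .
\]
\end{prop}

\begin{proof}
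Let $\Lambda\subset D$ be the Hurwitz order. Since $\Lambda$ is Euclidean, every point of $X(\bQ)$ can be written as $[\mathbf v,y]$, with $\mathbf v\in\Lambda^{46}$ unimodular and $y\in M(\bQ)$.

The pullback of $L$ to $\mathrm{St}\times M$ is the pullback of $\cO_M(15)$. Away from a fixed finite set of primes, $\mathbf v$ is an integral point of $\mathrm{St}$ and the metric comes from an integral model. At each remaining prime $p$, the vector $\mathbf v$ lies in a fixed compact subset of $\mathrm{St}(\bQ_p)$. At the real place the same is true of $\mathbf v/|\mathbf v|$, because $D$ is definite. Pl\"ucker coordinates are quadratic in $\mathbf v$. Therefore
\[
H_\cL([\mathbf v,y])\asymp|\mathbf v|^{184}H(y)^{15},
\]
where $H$ is the standard height on $\bP^{13}$.

The lattice $\Lambda^{46}$ has rank $184$. So a given $y$ contributes $O(B\,H(y)^{-15})$ points of height at most $B$, uniformly in $y$. The number of $y$ with $H(y)\leq T$ is $O(T^{14})$. Summing over $y$ gives $O(B)$ points in all, and $O(B/T)$ points with $H(y)>T$.

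For fixed $y$, the map $\bP^{183}\dashrightarrow X$ given by $\mathbf v\mapsto[\mathbf v,y]$ is either non-dominant or of degree $60$. In the second case it is a twist of $\widetilde U\to\overline U$. So the points with $H(y)\leq T$ form a thin set, and it suffices to take $T$ large.
\end{proof}

It remains to choose a metric that detects this concentration. We use the fact that thin sets are small modulo many primes, as in \cite{BL19}.

\begin{proof}[Proof of Theorem \ref{theo:constant}]
Start with any adelic metric $\cL$ and put $c=c(\cL)$. Let $\Theta=\Theta_{c/4}$ be given by Proposition \ref{prop:tail}. Let $\mu$ be the probability measure proportional to $\tau_\cL$. It is the product of the probability measures $\mu_v$ proportional to the $\tau_v$.

For all but finitely many $p$, each residue class in $X(\bF_p)$ has $\tau_p$-measure at most $p^{-183}$, with equality on $U(\bF_p)$. By the Lang--Weil estimate, a set of $\theta p^{183}$ residue classes thus has $\mu_p$-measure at most $\theta+o(1)$.

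Write $\Theta$ as a finite union of images of single maps as above. By \cite[Theorem 3.6.2]{Ser08}, for each of these images there are a constant $\theta<1$ and infinitely many primes $p$ modulo which it meets at most $\theta p^{183}$ residue classes. Hence there is a finite set $\Sigma$ of good primes with the following property. Call a fiber of $U(\bA_\bQ)\to\prod_{p\in\Sigma}X(\bF_p)$ a \emph{cell}. Then the cells over those tuples of residue classes which are not reductions of points of $\Theta$ have total $\mu$-measure at least $1/2$.

Let $W_1,\dots,W_j$ be these cells. Let $Q_i\subset X(\bQ)$ be the set of points having the same reductions at $\Sigma$ as $W_i$. The $Q_i$ are disjoint from each other and from $\Theta$, so
\[
\sum_i\liminf_{B\to\infty}\frac{N(Q_i,\cL,B)}B\leq\frac c4<\sum_ic\,\mu(W_i).
\]
So for some index $i$ we have
\begin{equation}\label{eq:cell}
\liminf_{B\to\infty}\frac{N(Q_i,\cL,B)}B<c\,\mu(W_i).
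\end{equation}

For an integer $r\geq1$ define a new adelic metric $\cL_r$. At each $p\in\Sigma$, multiply $\|\cdot\|_p$ by $p^{-r}$ outside the residue class prescribed by $W_i$. Make no other change. The Tamagawa measure is unchanged on $W_i$, so $c(\cL_r)\geq c\,\mu(W_i)$ by \eqref{eq:constant}. The height is unchanged on $Q_i$ and is multiplied by at least $2^r$ elsewhere. By Proposition \ref{prop:tail},
\[
N(X(\bQ),\cL_r,B)\leq N(Q_i,\cL,B)+O(2^{-r}B),
\]
with an implied constant independent of $r$. For large $r$, this and \eqref{eq:cell} give
\[
\liminf_{B\to\infty}\frac{N(X(\bQ),\cL_r,B)}B<c(\cL_r).
\]
Together with Lemma \ref{lemm:MU}, this proves the theorem for $\cL_r$.
\end{proof}

\end{document}
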